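\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rb}{\overline\rho}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sel}{Sel}
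\DeclareMathOperator{\Sha}{Sha}
\numberwithin{equation}{section}

\begin{document}

\title{Lifting $N$-dimensional Galois representations to the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80}

\begin{abstract}
Suppose that a mod $\ell$ representation $\rb:G_F\to GL_N(k)$ of the absolute Galois group of a number field, with $N\geq3$, has image containing $SL_N(k)$. We prove that $\rb$ has a finitely ramified lift to $GL_N(W(k))$ for every odd $\ell$, and for $\ell=2$ if $N$ is odd or $k\supseteq\F_4$. Nothing is assumed at the places dividing $\ell\infty$. For all $\ell$, lifts with a given determinant obey a local--global principle. We also lift every semisimple representation of dimension less than $(\ell-1)(\ell-2)$ to an unramified extension of $W(k)$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a number field $F$, a finite field $k$ of characteristic $\ell$, and a continuous representation $\rb:G_F\to GL_N(k)$. The smallest ring of characteristic zero to which one can hope to lift $\rb$ is the Witt ring $W=W(k)$. Ramakrishna \cite{Ram} found a method for producing finitely ramified lifts to $W$ when $N=2$. Manoharmayum \cite{Man} obtained such lifts for $N\geq3$ and image containing $SL_N(k)$, under three further assumptions: $\ell>N^{3[F:\Q]N}$, some complex conjugation has non-scalar image, and $H^0(F_v,\ad^0\rb(1))=0$ for all $v|\ell$. We show that a lift exists without any of the three.

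To state the result, write $\ad$ and $\ad^0$ for the conjugation action on all matrices and on matrices of trace zero. Let $r_2$ be the number of complex places of $F$, and put
\[
\delta=r_2(N^2-1)+\sum_{v\ \mathrm{real}}\bigl(N^2-\dim H^0(F_v,\ad\rb)\bigr).
\]
Then $\delta=0$ if $F$ is totally real and every complex conjugation has scalar image, and $\delta\geq2N-2$ otherwise. We say that $\rho:G_F\to GL_N(W)$ \emph{moves with $\delta$ parameters} if it is the value at $T=0$ of a finitely ramified representation over $W[[T_1,\dots,T_\delta]]$ with constant determinant, whose partial derivatives at $0$ are linearly independent in $H^1(F,\ad^0\rho)[1/\ell]$.

\begin{mainthm}
Let $N\geq3$, let $F$ be any number field and $k$ any finite field, and let $\rb:G_F\to GL_N(k)$ be continuous with image containing $SL_N(k)$. Let $\chi:G_F\to W^\times$ be a continuous lift of $\det\rb$.
\begin{enumerate}
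\item[(a)] There is a finitely ramified lift $\rho:G_F\to GL_N(W)$ of $\rb$ with determinant $\chi$ if and only if every $\rb|_{G_{F_v}}$ has a lift to $W$ with determinant $\chi$. In that case $\rho$ can be chosen to move with $\delta$ parameters.
\item[(b)] The local condition in \textup{(a)} holds
\begin{itemize}
\item for every $\chi$, if $\ell\nmid N$;
\item for the Teichm\"uller lift of $\det\rb$, if $\ell$ is odd;
\item for some $\chi$ of finite order, if $\ell=2$ and $k\supseteq\F_4$.
\end{itemize}
\item[(c)] If $\ell\nmid N$ and $H^0(F_v,\ad^0\rb(1))=0$ for all $v|\ell$, then some global deformation condition for $\rb$ with determinant $\chi$ has universal deformation ring $W[[T_1,\dots,T_\delta]]$.
\end{enumerate}
\end{mainthm}

Part (c) contains the main theorem of \cite{Man}, with $\ell>N^{3[F:\Q]N}$ replaced by $\ell\nmid N$. When $\ell|N$ the determinant cannot be prescribed freely (Example \ref{sharp}). We do not know whether the hypothesis at $\ell$ can be removed from (c). The existence of a lift is left undecided only when $\ell=2$, $N$ is even and $[k:\F_2]$ is odd, and there (a) reduces it to a local question.

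The method also applies to small images. We prove that every semisimple $\rb$ of dimension $N<(\ell-1)(\ell-2)$ has a finitely ramified lift to an unramified extension of $W$. For $\ell\geq5$ the same holds in any dimension, provided that certain explicit simple groups are not involved in the image. See Theorem \ref{semisimple}, which, unlike the Main Theorem, uses the classification of finite simple groups.

The proof follows the two-stage plan of Fakhruddin, Khare and Patrikis \cite{FKP}. One first lifts modulo every power of $\ell$, allowing new ramification at each step as in \cite{KLR}. One then freezes the ramification and continues by a Newton iteration. Three things are needed to do this over $W$ and for small $\ell$. The first is local: we construct lifts to $W$ with determinant of finite order even when $\ell|N$ (Theorem \ref{finitedet}), and we make them unobstructed without extending the coefficients (Proposition \ref{generic}). The second concerns the step modulo $\ell^2$, where a quadratic reciprocity constraint appears if $\ad^0\rb$ and its Tate dual have a common constituent. The third concerns cohomology classes inflated from the image. We detect these by unipotent ramification, since $W$ lacks the roots of unity needed for diagonal ramification.

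Here is how the results compare with other work. Theorem 6.21 of \cite{FKP} gives finitely ramified lifts over any number field. It requires $\ell$ to be large in terms of $N$, makes hypotheses on $F(\mu_\ell)$, and assumes that suitable local lifts exist, smooth at the places above $\ell$. Luo \cite{Luo1} proved that every residual representation of a local Galois group lifts to $W$, with no control of determinant or smoothness. Both of our local arguments develop his induction along a Loewy series. In \cite{Luo2} he proved that every $\rb$ has a finitely ramified lift to characteristic zero, but over a ramified extension of $W$. Ramified coefficients are necessary in general: for every odd $\ell$, Scavia \cite{Sca} found non-semisimple representations which do not lift modulo $\ell^2$. In \cite[Remark 1.2]{Luo2} it is conjectured that all semisimple $\rb$ lift to $W$, and a proof is announced for later work. We prove the cases described above, not the whole conjecture.

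\begin{notation}
All representations are continuous. In the global arguments either $N\geq3$, or $N=2$ and $\ell$ is odd. We put $E=W[1/\ell]$ and write $\omega$ for the $\ell$-adic cyclotomic character. A decomposition group at $v$ is $G_v$, and $\rho_v=\rho|_{G_v}$. For $v\nmid\ell\infty$ we write $q_v$ for the norm of $v$, $\sigma_v$ for a Frobenius element, and $\tau_v$ for a generator of the $\ell$-part of tame inertia.

We put $\g=\mathfrak{sl}_N(W)$, $\g_j=\g/\ell^j\g$ and $M=\g_1$. The $k$-dual of $M$ is $M^\vee=\mathfrak{gl}_N(k)/k$. A dagger denotes the Tate dual, and $M^\dagger=M^\vee(1)$ by means of $\Tr=\Tr_{k/\F_\ell}$. The kernel of $SL_N(W)\to SL_N(W/\ell^n)$ is $\Gamma_n$, and the $E_{ij}$ are the matrix units.
\end{notation}

\section{Preliminaries}

\subsection{Global duality}

Let $A$ be a finite $W[G_F]$-module. Let $\Sigma$ be a finite set of places containing those dividing $\ell\infty$ and those where $A$ ramifies. Write $\Sha^i_\Sigma(A)$ for the classes in $H^i(G_{F,\Sigma},A)$ which vanish at every $v\in\Sigma$. Submodules $\cL_v\subseteq H^1(F_v,A)$, for $v\in\Sigma$, define a Selmer group $\Sel\subseteq H^1(G_{F,\Sigma},A)$. Their annihilators define the dual Selmer group $\Sel^\dagger\subseteq H^1(G_{F,\Sigma},A^\dagger)$. We use the following results of Poitou, Tate and Wiles \cite[Chapter VIII]{NSW}.
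\begin{enumerate}
\item[(D1)] $\Sha^2_\Sigma(A)$ is dual to $\Sha^1_\Sigma(A^\dagger)$.
\item[(D2)] A family of local classes $(z_v)_{v\in\Sigma}$ is congruent modulo $\prod\cL_v$ to a class in $H^1(G_{F,\Sigma},A)$ if and only if it is orthogonal to $\Sel^\dagger$.
\item[(D3)] $\displaystyle\frac{|\Sel|}{|\Sel^\dagger|}=\frac{|H^0(F,A)|}{|H^0(F,A^\dagger)|}\prod_{v\in\Sigma}\frac{|\cL_v|}{|H^0(F_v,A)|}$.
\end{enumerate}
Deformation conditions are meant in the sense of \cite[\S2]{Man}. By (D1) and (D2), a global deformation condition with smooth local components and trivial dual Selmer group is represented by a power series ring over $W$ in $\dim_k\Sel$ variables.

\subsection{The adjoint module}

A \emph{root element} of $M$ is a $GL_N(k)$-conjugate of $E_{12}$. Root elements generate $M$ additively. Since $(1+\ell^nX)^\ell=1+\ell^{n+1}X$ when $X^2=0$, it follows that $\Gamma_2$ is the Frattini subgroup of $\Gamma_1$. Our convention on $N$ also ensures that
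\begin{equation}\label{torus}
\{\text{diagonal }t\equiv1\bmod\ell^n\}\longrightarrow(1+\ell^nW)^2,\qquad t\longmapsto(t_1/t_2,\det t)
\end{equation}
is surjective for all $n\geq1$.

Write $C(X)$ for the centraliser of $X$ in $M$. A \emph{pairing} is a biadditive map $\beta:M\times M\to\F_\ell$. It is \emph{admissible} if $\beta(X,C(X))=0$ for all root elements $X$. It is a \emph{trace pairing} if $\beta(X,Y)=\Tr(c\tr XY)$ for some $c\in k$.

\begin{lemma}\label{sln}
Let $N\geq3$. Then $H^0(SL_N(k),M^\vee)=H^1(SL_N(k),M^\vee)=0$, and every $SL_N(k)$-invariant pairing is a trace pairing.
\end{lemma}

\begin{proof}
For a transvection $u$ the matrix $uZu^{-1}-Z$ has rank at most $2$, so it vanishes if it is scalar. Hence the upper unitriangular group fixes only the line $kE_{1N}$ in $M^\vee$, and $H^0=0$. An equivariant additive map $M\to M^\vee$ therefore sends $E_{1N}$ to some $cE_{1N}$. The root elements form one $SL_N(k)$-orbit, so the map is $X\mapsto cX$. This gives the assertion on pairings.

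By \cite{Dor}, the standard representation of $SL_N(k)$ has universal deformation ring $k$ unless $(N,k)=(3,\F_2)$. Thus $H^1(SL_N(k),\mathfrak{gl}_N(k))=0$. This also holds in the excluded case, where $M$ is the projective Steinberg module. If $\ell\nmid N$, then $M^\vee$ is a summand of $\mathfrak{gl}_N(k)$ and we are done. If $\ell|N$, then $H^1(SL_N(k),M^\vee)$ embeds in $H^2(SL_N(k),k)$, which vanishes by the known Schur multipliers \cite{Atlas} unless $(N,k)=(4,\F_2)$. In that case $M^\vee$ is a non-split extension of $k$ by the simple module of dimension $14$. The latter has one-dimensional $H^1$ \cite{Ben}, and the long exact sequence gives the result.
\end{proof}

\begin{lemma}\label{pairings}
If $\ell\geq5$, every admissible pairing has the form
\[
\beta(X,Y)=\Tr\bigl(c\tr XY+\lambda([X,Y])\bigr)
\]
for unique $c\in k$ and $\lambda\in M^\vee$.
\end{lemma}

\begin{proof}
Write $\beta=\sum_\theta\Tr\beta_\theta$, where $\theta\in\Gal(k/\F_\ell)$ and $\beta_\theta$ is $k$-valued, linear in $X$ and $\theta$-semilinear in $Y$. Scaling $X$ and $Y$ separately shows that each $\beta_\theta$ vanishes on the pairs $(X,C(X))$ with $X$ a root element. The space $P_\theta$ of such forms is stable under conjugation by $1+aZ$, for $Z$ a root element and $a\in\F_\ell$. This action is polynomial in $a$ of degree at most $4<\ell$. So $P_\theta$ is stable under its linear term,
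\[
B\longmapsto B([Z,\cdot],\cdot)+B(\cdot,[Z,\cdot]).
\]
If $\theta\neq1$, scaling $Z$ shows that $P_\theta$ is stable under each of the two terms separately. As $E_{1N}$ generates $M$ as a module over itself and $B(E_{1N},E_{1N})=0$ for all $B\in P_\theta$, we get $P_\theta=0$.

Elements of $P_1$ factor through the quotient $Q$ of $M\otimes_kM$ by the Lie submodule generated by the spaces $E_{ij}\otimes C(E_{ij})$, $i\ne j$. This quotient is graded by the root lattice and carries an action of $S_N$. Since $E_{1N}$ generates $M$ under the strictly lower triangular matrices, $E_{1N}\otimes M/C(E_{1N})$ generates $Q$ under them. Thus all weights of $Q$ lie below the highest root, which has multiplicity at most one. By symmetry, the non-zero weights of $Q$ are roots and have multiplicity at most one. The zero weight space is spanned by $E_{1N}\otimes E_{N1}$ and the images of the $N-1$ simple root spaces. Hence $\dim Q\leq N^2$. The forms in the statement already account for $N^2$ dimensions.
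\end{proof}

\section{Galois cohomology}

In this section $L/F$ is a finite Galois extension with group $G$, and $\mu_\ell\subset L$. After fixing a generator of $\mu_\ell$, each $a\in L^\times$ has a Kummer character $\kappa_a:G_L\to\F_\ell$. For a prime $\q\nmid\ell$ of $L$ we normalise $\tau_\q$ so that $\kappa_a(\tau_\q)=v_\q(a)$. Call $\q$ \emph{split} if the prime of $F$ below it splits completely in $L$.

The next result is a variant of an argument going back to Neukirch (compare \cite[\S IX.2]{NSW}). It plays the role of the doubling method of \cite{KLR}.

\begin{proposition}\label{kummer}
Let $\Omega\supseteq L$ be a finite Galois extension of $F$. Let $\Sigma$ be a finite set of places of $F$ containing those dividing $\ell\infty$ and those ramified in $\Omega$. Suppose given $c_\q\in\F_\ell$ for each split prime $\q\nmid\ell$ above $\Sigma$. Let $\gamma\in\Gal(\Omega/L)$ have the same image as $\prod\tau_\q^{c_\q}$ in the maximal elementary abelian $\ell$-quotient.

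Then there are $a\in L^\times$ and split primes $w_0,\dots,w_\ell$ of $L$, lying over distinct primes outside $\Sigma$ and with Frobenius conjugate to $\gamma$, such that:
\begin{enumerate}
\item at each $\q$ as above, $\kappa_a$ is unramified with $\kappa_a(\sigma_\q)=c_\q$, and $\kappa_a$ is trivial at the other places above $\Sigma$;
\item $\kappa_a(\tau_{w_j})=1$ for all $j$, and $\kappa_a$ is unramified elsewhere;
\item $\kappa_a$ is trivial at $gw_j$ for all $j$ and all $g\neq1$ in $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L'$ be the maximal elementary abelian $\ell$-extension of $L$ unramified outside $\Sigma$. Choose $\gamma'\in\Gal(\Omega L'/L)$ restricting to $\gamma$ and to $\prod\tau_\q^{c_\q}$. We consider only split primes $w$ outside $\Sigma$ with Frobenius conjugate to $\gamma'$. A unit at $\q$ with the Kummer character required in (1) has Artin symbol $\tau_\q^{-c_\q}$ in $L'$. So the id\`ele formed from these units and a uniformiser at $w$ has trivial symbol in $L'$. Class field theory gives $\pi_w\in L^\times$ satisfying (1), with valuation $1$ modulo $\ell$ at $w$ and $0$ modulo $\ell$ at every other prime.

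Define functions $G\setminus\{1\}\to\mu_\ell$ by the power residue symbols
\[
\lambda_{w,w'}(g)=\left(\frac{\pi_w}{gw'}\right),\qquad s_w=\lambda_{w,w}.
\]
Here $w'$ either equals $w$ or lies over a different prime of $F$. For such a function $f$ put $f^*(g)=g(f(g^{-1}))$. The Hilbert symbol of $\pi_w$ and $g\pi_{w'}$ is trivial away from $w$ and $gw'$. Reciprocity therefore gives $\lambda_{w',w}=\lambda_{w,w'}^*$, and in particular $s_w=s_w^*$.

We claim that $s_w^{-1}=ff^*$ for some $f$. If $\ell$ is odd, take $f=s_w^{-1/2}$. If $\ell=2$, it suffices to show that $s_w(g)=1$ when $g$ has order $2$. Induce the quadratic character of $\pi_w$ from $L$ to $L^g$, and consider the second Stiefel--Whitney class of this real representation. At each place of $L^g$ not below $w$, the representation is either unramified or has a trivial summand, so the class vanishes there. By reciprocity it vanishes at the remaining place, where it equals the Hilbert symbol $(\pi_w,g\pi_w)_w=s_w(g)$. This proves the claim. Fix such an $f_s$ for each value $s$ of $s_w$ which occurs.

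Now choose primes one after another, sorting them into lists according to the value of $s_w$. Suppose that no list has $\ell+1$ members yet. For every non-empty list $w_0,\dots,w_{r-1}$, with value $s$, require of the next prime $w$ that
\[
\lambda_{w_{r-1},w}=f_s,\qquad\lambda_{w_0,w}=f_s^*\ \text{ if }r=\ell,\qquad\lambda_{w_i,w}=1\ \text{ otherwise}.
\]
These are conditions on Frobenius in the fields $L((g\pi_{w_i})^{1/\ell})$. Each of these fields is ramified at a prime $gw_i$ where the others and $\Omega L'$ are not. So the Chebotarev theorem supplies $w$.

There are finitely many lists, so eventually one becomes $w_0,\dots,w_\ell$. With indices modulo $\ell+1$ we then have $\lambda_{w_{j-1},w_j}=f_s$ and $\lambda_{w_{j+1},w_j}=f_s^*$, while $\lambda_{w_i,w_j}=1$ for the other $i\neq j$. Take $a=\prod_j\pi_{w_j}$. It satisfies (3) because $sf_sf_s^*=1$, and (1) because $\ell+1\equiv1\bmod\ell$.
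\end{proof}

Suppose that $G_F$ acts on $M$ through $G$, and let $X'\in M$. By the double coset formula, the class $\varepsilon=\operatorname{cor}_{L/F}(\kappa_aX')\in H^1(F,M)$ restricts to $\kappa_aX'$ at each $w_j$ and is unramified at all other primes of $F$. At a split $\q\nmid\ell$ above $\Sigma$ it satisfies
\begin{equation}\label{effect}
\varepsilon(\sigma_\q)=\sum_{g\in G}c_{g^{-1}\q}\,gX',
\end{equation}
and it is trivial at the remaining places of $\Sigma$. We always choose $\sigma_{w_j}$ in $\ker\kappa_a$.

\section{Local deformations}

\subsection{Lifts with determinant of finite order}

\begin{theorem}\label{finitedet}
Let $K$ be a finite extension of $\Q_p$, where $p=\ell$ is allowed. Assume that $\ell$ is odd or that $k\supseteq\F_4$. Then every $\bar r:G_K\to GL_N(k)$ has a lift to $GL_N(W)$ whose determinant has finite order.
\end{theorem}

\begin{proof}
Let $J\subset G_K$ be the subgroup fixing the cyclotomic $\Z_\ell$-extension $\bigcup K_n$, and write $G_K=J\rtimes\gamma^{\Z_\ell}$. By the assumption on $k$ there is a character $\eta:G_K/J\to1+\ell W$ such that $\omega\eta^{-2}$ has finite order. We need two facts.

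First, each simple $k[G_K]$-module $S$ has a lift $\tilde S$ to $W$ with finite image, in such a way that all the maps
\begin{equation}\label{homs}
\Hom_J(\tilde S,\tilde S')\longrightarrow\Hom_J(S,S')
\end{equation}
are onto. Indeed, finite quotients of $G_K$ are solvable. For $\ell$-solvable groups, Isaacs \cite{Isa} attaches to each irreducible Brauer character a canonical ordinary character lifting it, compatibly with Galois conjugation and with passage to constituents on normal subgroups. This character has the same field of values as the Brauer character, so by \cite{Car} it is realised over the corresponding unramified ring. Restriction of scalars gives $\tilde S$. The two sides of \eqref{homs} then have the same rank, which gives surjectivity.

Second, let $A$ be a $W[G_K]$-lattice or the reduction of one, and put $H^i_{\mathrm{Iw}}(A)=\varprojlim H^i(K_n,A)$. Local duality identifies $H^2_{\mathrm{Iw}}(A)$ with the coinvariants $A(-1)_J$, and there is the standard exact sequence
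\[
H^1_{\mathrm{Iw}}(A)\longrightarrow H^1(K,A)\xrightarrow{\ \partial\ }\bigl(A(-1)_J\bigr)^{\gamma=1}\longrightarrow0 .
\]
Suppose that $A$ is a lattice and $A(-1)_J$ is torsion-free. Then $H^1_{\mathrm{Iw}}(A)\to H^1_{\mathrm{Iw}}(A/\ell)$ is onto. Hence $\xi\in H^1(K,A/\ell)$ lifts to $H^1(K,A)$ as soon as $\partial\xi$ lifts to a $\gamma$-invariant element of $A(-1)_J$.

Now let $V$ be the space of $\bar r$, and let $V^i$ be its radical filtration as a $J$-module. This filtration is $G_K$-stable. Write $V^i/V^{i+1}=U_i(i)$ and $U=\bigoplus U_i$. Put $\bar A_i=\Hom(U_i(i),V^{i+1})$, and let $\xi_i\in H^1(K,\bar A_i)$ be the class of $V^i$. The dual of $\bar A_i(-1)_J$ is
\[
\Hom_J(V^{i+1},U_i(i+1))=\Hom_J(U_{i+1},U_i).
\]
Using the reduced trace form of the semisimple algebra $\End_J(U)$, we may therefore view $\partial\xi_i$ as a $G_K$-map $x_i:U_i\to U_{i+1}$.

We lift the chain $U_0\to U_1\to\cdots$. Let $W^{[a,b]}$ be the chain with $W$ in degrees $a,\dots,b$ and identity maps. As a chain of semisimple $J$-modules, $U$ is a direct sum of chains $U_{ab}\otimes W^{[a,b]}$. The chain maps $W^{[a,b]}\to W^{[a',b']}$ form a free module of rank one if $a'\leq a\leq b'\leq b$ and vanish otherwise, and the same holds modulo $\ell$. So $\gamma$ acts by a block triangular matrix, whose diagonal blocks make each $U_{ab}$ a $G_K$-module. Splitting a composition series of each $U_{ab}$ over $J$, we obtain
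\[
U=\bigoplus_\alpha S_\alpha\otimes W^{[a_\alpha,b_\alpha]}
\]
with simple $G_K$-modules $S_\alpha$. Here $\gamma$ acts diagonally, followed by a unitriangular automorphism $u$ of the chain of $J$-modules. Put
\[
\tilde U=\bigoplus_\alpha\bigl(\tilde S_\alpha\otimes\eta^{-a_\alpha-b_\alpha}\bigr)\otimes W^{[a_\alpha,b_\alpha]} .
\]
By \eqref{homs} we can lift $u$ to a unitriangular automorphism of this chain of $J$-modules. Compose the action of $\gamma$ with it. The result is a chain of $G_K$-lattices $\tilde x_i:\tilde U_i\to\tilde U_{i+1}$ lifting the given one. The algebra $\End_J(\tilde U)$ lifts $\End_J(U)$, so it is a product of matrix algebras over unramified rings and its reduced trace form is perfect.

We now construct, by descending induction, a lift $\tilde V^i$ of $V^i$ with quotient $\tilde U_i(i)$. Given $\tilde V^{i+1}$, put $A_i=\Hom(\tilde U_i(i),\tilde V^{i+1})$. The natural map from $A_i(-1)_J$ to the $W$-dual of $\Hom_J(\tilde U_{i+1},\tilde U_i)$ is bijective modulo $\ell$ and has free target, so it is bijective. Thus $A_i(-1)_J$ is torsion-free, and $\tilde x_i$ is an invariant lift of $\partial\xi_i$. So $\xi_i$ lifts, and this gives $\tilde V^i$.

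Finally, $\det\tilde V^0$ has finite order because $\sum_{i=a}^b(2i-a-b)=0$.
\end{proof}

For $p\neq\ell$, the same centring of Jordan blocks is used in \cite[\S4]{Luo2}.

\subsection{Unobstructed lifts}

\begin{proposition}\label{generic}
Let $K$ be a finite extension of $\Q_\ell$. Every $r:G_K\to GL_N(W)$ is a uniform limit of representations $r':G_K\to GL_N(W)$ with $\det r'=\det r$ and $\Hom_{G_K}(r',r'(1))=0$.
\end{proposition}

\begin{proof}
We may work over $E$, since $GL_N(W)$ is open in $GL_N(E)$. We may ignore the determinant, since a character close to $1$ has an $N$-th root close to $1$.

For a representation $A$ over $E$, the space $Z^1(A)$ of cocycles has dimension $(1+[K:\Q_\ell])\dim A+h^2(A)$, where $h^2=\dim H^2$. Embed it in a power of $A$ by evaluating on a finite set of topological generators of $G_K$. If $A_j\to A$, every limit point of the $Z^1(A_j)$ in a Grassmannian lies in $Z^1(A)$. By compactness,
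\begin{equation}\label{limit}
A_j\to A\ \text{ and }\ h^2(A_j)\geq h^2(A)\quad\Longrightarrow\quad Z^1(A_j)\to Z^1(A).
\end{equation}

Let $V$ be the space of $r$ over $E$, with radical filtration $V^i$ and layers $P_i$. Choose an integer $n(S)$ for each simple module $S$, with $n(S(1))=n(S)+1$. Let $\lambda_s$ be the unramified character sending Frobenius to $s\in1+\ell W$. Form $P_{i,s}$ by twisting each constituent $S$ of $P_i$ by $\lambda_s^{i-n(S)}$. We claim that, as $s\to1$, the module $V^i$ is a limit of filtered modules $V^i_s$ with layers $P_{j,s}$, $j\geq i$. Given $V_s^{i+1}$, we have
\[
\dim\Hom_{G_K}(V^{i+1}_s,P_{i,s}(1))\geq\dim\Hom_{G_K}(P_{i+1},P_i(1))=\dim\Hom_{G_K}(V^{i+1},P_i(1)),
\]
because $S\subseteq P_i$ and $S(1)\subseteq P_{i+1}$ receive the same twist. By local duality, \eqref{limit} applies to the modules $\Hom(P_{i,s},V_s^{i+1})$, and the claim follows by descending induction. Avoiding countably many values of $s$, we may therefore assume that $V$ has a filtration with semisimple layers $V^i/V^{i+1}=U_i(i)$ such that
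\begin{equation}\label{weights}
\Hom_{G_K}(U_i,U_j(n))=0\qquad\text{for all $i,j$ and all $n\neq0$.}
\end{equation}

Let $B=\End_{G_K}(\bigoplus U_i)$, a graded semisimple algebra. Consider the class of $V^i/V^{i+2}$ in $H^1(K,\Hom(U_i,U_{i+1})(1))$. Project the semisimple module $\Hom(U_i,U_{i+1})$ onto its invariants, and apply the valuation $H^1(K,E(1))\to E$. This gives $\nu_i\in\Hom_{G_K}(U_i,U_{i+1})$, and hence $\nu=(\nu_i)\in B_1$.

By \eqref{weights} we have $H^2(K,\Hom(U_i(i),V^{i+2}))=0$. So the map
\[
Z^1\bigl(\Hom(U_i(i),V^{i+1})\bigr)\longrightarrow\Hom_{G_K}(U_i,U_{i+1})
\]
is onto, and $h^2(\Hom(U_i(i),V^{i+1}))$ depends only on the layers. Using \eqref{limit} and descending induction again, any small change of $\nu$ can be realised by a small change of $V$ with the same layers.

Over $\overline E$ the group $B_0^\times$ has finitely many orbits on $B_1$, since a chain of linear maps is determined by ranks. So we can arrange that $[B_0,\nu]=B_1$. By the trace form, no non-zero element of $B_{-1}$ then commutes with $\nu$. But by \eqref{weights} a $G_K$-map $V\to V(1)$ sends $V^i$ into $V^{i-1}(1)$ and is determined by the element of $B_{-1}$ which it induces. That element commutes with $\nu$, so the map is zero.
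\end{proof}

\subsection{Charts}

Let $v$ be a place of $F$ and $r:G_v\to GL_N(W)$ a representation. Put
\[
d_v=\begin{cases}[F_v:\Q_\ell](N^2-1)&v|\ell,\\0&v\nmid\ell\infty,\\-\dim H^0(F_v,\g\otimes E)&v|\infty.\end{cases}
\]
Take a representation over a power series ring over $W$, with value $r$ at the origin and constant determinant, and conjugate it by $1+(y_{ij})$ with $N^2$ new variables. Call the result $R(y)$. Its logarithmic derivative at $0$ is a linear map $dR$ from a free $W$-module to $Z^1(G_v,\g)$. Let $Z_v$ be the saturation of its image; it contains the coboundaries. We call $R$ a \emph{chart at $r$} if $Z_v$ has rank $N^2-1+d_v$. It has \emph{depth} $c$ if $\ell^cZ_v$ lies in the image of $dR$.

For $v\nmid\ell\infty$ and $c\geq2$, call $r$ \emph{special of depth $c$} if it is tame and
\begin{equation}\label{special}
r(\sigma_v)=btb^{-1},\qquad r(\tau_v)=b(1+xE_{12})b^{-1}.
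\end{equation}
Here $b\in GL_N(W)$, $x\in\ell^cW$, and $t\equiv1\bmod\ell$ is diagonal, with $t_1/t_2=q_v$ and with entries pairwise incongruent modulo $\ell^c$.

\begin{lemma}\label{charts}
There is a chart at $r$ if $v\nmid\ell$, and also if $v|\ell$ and $\Hom_{G_v}(r,r(1))=0$. For $v\nmid\ell\infty$, an unramified $r$ has a chart of depth $2$, and a special $r$ of depth $c$ has a chart of depth $c$. If $b=1$ and $x=0$, then for the latter chart $Z_v$ consists of the cocycles $z$ with
\begin{equation}\label{tangent}
z(\sigma_v)_{11}=z(\sigma_v)_{22},\qquad z(\tau_v)\in WE_{12}.
\end{equation}
\end{lemma}

\begin{proof}
For $v|\infty$ use the constant family. For $v\nmid\ell\infty$, keep $r$ fixed on the inertia group $I$ and multiply $r(\sigma_v)$ by $\exp(\ell^2\sum y_iZ_i)$, where the $Z_i$ form a basis of $\g^I$. Over $E$ this gives all unramified classes, so the rank is $N^2-1$. If $r$ is unramified, the depth is $2$.

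Let $v|\ell$, and put $d=N^2-1+d_v$ and $h=\dim H^2(F_v,M)$. The lifting ring with fixed determinant has a presentation with $d+h$ variables and $h$ relations \cite{Maz}. By hypothesis and local duality, $Z^1(G_v,\g)$ has rank $d$. So the Jacobian has rank $h$ at $r$. The implicit function theorem gives a convergent family in $d$ variables, which becomes integral after rescaling them.

If $r$ is special, we may take $b=1$. Replace $x$ by $x+y_0$ and $t$ by $t\exp(\ell^2\sum y_iH_i)$, where the $H_i$ form a basis of the diagonal matrices in $\g$ with equal first two entries. Record a cocycle as $(z(\sigma_v),z(\tau_v))$. The image of $dR$ is spanned by $(0,E_{12})$, the $(\ell^2H_i,0)$, and pairs congruent to $((1-t_i/t_j)E_{ij},0)$ modulo $x$, for $i\neq j$. After division by powers of $\ell$ not exceeding $\ell^c$, these $N^2-1$ vectors are independent modulo $\ell$. The assertions follow.
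\end{proof}

\subsection{Smooth deformation conditions away from $\ell$}

This subsection is needed only for part (c) of the Main Theorem. We assume $\ell\nmid N$, so that any lift can be twisted to have determinant $\chi$. The first lemma is the minimally ramified condition of \cite[\S2.4.4]{CHT}, which we need without enlarging $k$.

\begin{lemma}\label{minimal}
For $v\nmid\ell$ there is a smooth deformation condition for $\rb_v$ with determinant $\chi$ whose tangent space is $H^1_{\mathrm{nr}}(F_v,M)$, or $0$ if $v|\infty$.
\end{lemma}

\begin{proof}
Let $I$ be the inertia group, with $I=G_v$ if $v|\infty$. It suffices to find a lift $r$ for which $\End_I(r)\to\End_I(\rb_v)$ is onto. The centraliser of $r|_I$ is then smooth, so after twisting $r$ the lifts whose restriction to $I$ is conjugate to $r|_I$ form the required condition. For $v|\infty$, decompose $\rb_v$ into characters and regular representations and lift these.

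For finite $v$ write $I=P\rtimes\Z_\ell$, with $P$ of order prime to $\ell$. Over $\bar k$, every $I$-module is a sum of modules $\operatorname{Ind}_{I_\theta}^I(\theta\otimes J_m)$. Here $\theta$ is an irreducible representation of $P$, extended uniquely to its stabiliser $I_\theta$, and $J_m$ is a unipotent Jordan block for $I_\theta/P$. Lift $J_m$ to a Jordan block, and lift $\theta$ with Teichm\"uller determinant; the latter lift exists and is unique since $\ell\nmid\dim\theta$. All homomorphisms between such modules lift, and the construction respects automorphisms of $I$ and of $\bar k$. So the semilinear Frobenius defining the $k$-structure lifts, and its fixed vectors descend the lift to $W$. In the same way the action of $\sigma_v$ lifts.
\end{proof}

\begin{lemma}\label{steinberg}
Suppose that $\rb$ and $\chi$ are unramified at $v\nmid\ell\infty$, that $q_v\equiv1\bmod\ell$, and that $g=\rb(\sigma_v)$ is regular unipotent. Then there is a smooth deformation condition with determinant $\chi$ whose tangent space has dimension $N-1$ and is a complement to $H^1_{\mathrm{nr}}(F_v,M)$.
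\end{lemma}

\begin{proof}
Take the lifts having a stable flag with $V^i/V^{i+1}=\eta\omega^i$, where $\eta\equiv1$ is determined by $\chi$. The flag is determined by the lift, since $V^{i+1}=(\sigma_v-\eta\omega^i(\sigma_v))V^i$. So this is a deformation condition.

To lift along a small surjection $A\to A'$, suppose that $V^{i+1}$ has been lifted. The obstruction to lifting $V^i$ lies in $H^2(F_v,\overline V^{i+1})$, which maps isomorphically to $H^2(F_v,k(1))$ by local duality. Its image is an obstruction to the surjectivity of $H^1(F_v,A(1))\to H^1(F_v,A'(1))$, and so vanishes by Kummer theory.

The tangent space comes from cocycles with values in the strictly upper triangular matrices $\mathfrak n$. Since $\mathfrak n\subseteq(g-1)M$ and $\mathfrak n^g=M^g$, it is the second summand in $H^1(F_v,M)=M/(g-1)M\oplus M^g$.
\end{proof}

\section{Constructing global lifts with finite ramification}

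Fix $\rb:G_F\to GL_N(k)$ and a lift $\chi$ of $\det\rb$; by class field theory $\chi$ is finitely ramified. All lifts in this section have determinant $\chi$. Put
\[
\cG=\{(g,\omega(\gamma))\ :\ \gamma\in G_F,\ g\in GL_N(W),\ g\equiv\rb(\gamma),\ \det g=\chi(\gamma)\}.
\]
A lift $\rho_n$ modulo $\ell^n$ determines a homomorphism $\tilde\rho_n:G_F\to\cG/\Gamma_n$. Let $\Hb$ be the commutator subgroup of the image of $\rb$, and let $\cH$ be its preimage in $SL_N(W)$. Then $\cH$ is a normal subgroup of $\cG$. Let $\cX\subset M$ consist of the root elements, together with $E_{11}+E_{22}$ if $\ell=2$.

A class $\psi$ in $H^1(\cG,M^\dagger)$ or $H^1(\cH,M^\vee)$ is \emph{detected} if $\langle\psi(u),X\rangle\neq0$ for some $u\in\cH$ and some nilpotent $X\in\g$ commuting with $u$.

\begin{definition}
We call $\rb$ \emph{ample} if the following hold.
\begin{enumerate}
\item[(A1)] $H^0(\Hb,M^\vee)=0$.
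\item[(A2)] There is no non-zero $G_F$-equivariant pairing $\beta:M\times M\to\F_\ell(1)$ with $\beta(X,Y)=-\beta(Y,X)$ for all $X,Y$, and with $\beta(X,C(X))=0$ for all $X\in\cX$.
\item[(A3)] Every non-zero class in $H^1(\cG,M^\dagger)$ is detected. If $\ell=2$, then in addition $H^1(\Hb,M^\vee)=0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{global}
Suppose that $\rb$ is ample and that every $\rb_v$ lifts to $W$ with determinant $\chi$. Then $\rb$ has a finitely ramified lift to $W$ with determinant $\chi$ which moves with $\delta$ parameters.
\end{theorem}

We first fix the Frobenius elements to be used. Since $\omega$ has infinite image, there is a diagonal $t\equiv1\bmod\ell^2$ with distinct entries such that $(t,t_1/t_2)\in\cG$. For $b\in GL_N(W)$ put
\[
s_b=(btb^{-1},t_1/t_2)\in\cG,\qquad X_b=bE_{12}b^{-1}.
\]
Suppose that $\tilde\rho_n$ is unramified at $w$ and that $\tilde\rho_n(\sigma_w)$ is sufficiently close to $s_b^{\ell^j}$. Adjusting $t^{\ell^j}$ by \eqref{torus}, we see that $\rho_{n,w}$ is the reduction of an unramified special representation with conjugating matrix $b$. Its depth depends only on $t$ and $j$.

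\subsection{Lifts with controlled infinite ramification}

\begin{proposition}\label{tower}
Let $\rb$ be ample. Let $\Sigma_0$ be a finite set of places containing those dividing $\ell\infty$ and those where $\rb$ or $\chi$ ramifies, and choose lifts $r_v$ to $W$ for $v\in\Sigma_0$. Then there are a lift $\rho:G_F\to GL_N(W)$ and an integer $c$ such that:
\begin{itemize}
\item $\rho_v$ is conjugate to $r_v$ for $v\in\Sigma_0$;
\item $(\rho,\omega)$ has image $\cG$;
\item $\rho_v$ is special of depth $c$ at all but finitely many of the ramified primes.
\end{itemize}
\end{proposition}

\begin{proof}
Let $L$ be the field cut out by $\rb$ and by $\chi$ and $\omega$ modulo $\ell^2$, and put $G=\Gal(L/F)$. At a prime $v\notin\Sigma_0$ which splits in $L$, the representation modulo $\ell^2$ given by
\begin{equation}\label{liftable}
\tau_v\mapsto1+\ell X,\quad\sigma_v\mapsto1+\ell Y,\qquad X\in\cX\cup\{0\},\ Y\in C(X),
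\end{equation}
lifts to $W$. For $X=E_{12}$, send $\tau_v$ to $1+\ell E_{12}$, lift $Y$ inside the centraliser of $E_{12}$, and correct by \eqref{torus}. For $X=E_{11}+E_{22}$, send $\tau_v$ to $\operatorname{diag}(-1,-1,1,\dots,1)$ and $\sigma_v$ to a block diagonal matrix. For $X=0$ take an unramified lift.

We add two kinds of primes to $\Sigma_0$. First, for each $X\in\cX$ add a prime $v_X$ which splits in $L$, with a lift of \eqref{liftable} for $Y=0$.

Second, choose finitely many pairs $(u,X)$ which together detect all non-zero elements of the finite group $H^1(\cG,M^\dagger)$. For each pair add a prime $v$ with $\rb(\sigma_v)\equiv u$ and with $q_v$ and $\chi(\sigma_v)$ very close to $1$. There is a matrix close to $1$ which conjugates $X$ to $q_vX$, and after scaling it has determinant $\chi(\sigma_v)$. Let $u'$ be its product with $u$. We take the approximation so good that $q_v\equiv1\bmod\ell^2$ and every cocycle $\cG\to M^\dagger$ has the same value at $(u',q_v)$ as at $u$. For $x\in2\ell W$ we then have the lift
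\[
r_v(\sigma_v)=u',\qquad r_v(\tau_v)=\exp(xX),
\]
and we start with $x=0$. Call these primes \emph{flexible}.

We construct lifts $\rho_n$ modulo $\ell^n$, finite sets $\Sigma_n$, and lifts $r_v$ to $W$ for $v\in\Sigma_n$. We require that $\rho_n$ be unramified outside $\Sigma_n$, that $\rho_{n,v}\equiv r_v$, and that $\tilde\rho_n$ be onto. For $n=1$ this has just been done. In passing from $n$ to $n+1$ we may conjugate each $r_v$ by $\Gamma_n$, and we may change $x$ by a multiple of $\ell^n$ at the flexible primes.

\medskip\noindent\emph{Step 1: lifting with the right behaviour on $\Sigma_n$.}
If $v$ is flexible and $\ell^n>2$, let $\cL_v$ be the line spanned by the cocycle $\sigma_v\mapsto0$, $\tau_v\mapsto X$. It records the permitted changes of $x$. In all other cases put $\cL_v=0$ for $v\in\Sigma_n$. By the formula for the tame symbol, a class $\psi$ is orthogonal to such a line exactly when $\langle\psi(\sigma_v),X\rangle=0$. For $\psi$ inflated from $\cG/\Gamma_n$ this value is $\langle\psi(u),X\rangle$, since conjugation by $\Gamma_1$ does not affect it. So no non-zero element of $\Sel^\dagger$ is inflated from $\cG/\Gamma_n$. When $\ell^n=2$ the same conclusion follows from (A1) and the last clause of (A3).

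Let $0\neq\psi\in\Sel^\dagger$. Then there are $\gamma'\in\ker\tilde\rho_n$ and $b$ with $\langle\psi(\gamma'),X_b\rangle\neq0$. Choose $\gamma$ mapping to $s_b$. As $\gamma$ acts trivially on $M^\dagger$, we have $\psi(\gamma^\ell\gamma')=\psi(\gamma')$. Add a prime $w$ with Frobenius close to $\gamma^\ell\gamma'$, and let $\cL_w$ consist of the classes which map inertia into $kX_b$. The new dual Selmer group lies in the old one and does not contain $\psi$.

After adding a finite set $Q$ of such primes, $\Sel^\dagger$ vanishes, and hence so does $\Sha^1(M^\dagger)$. By (D1) and (D2) there is a lift $\rho_{n+1}$, unramified outside $\Sigma_n\cup Q$, which agrees with the $r_v$ on $\Sigma_n$ after the permitted changes. For $w\in Q$, let $r_w$ be the unramified special lift of $\rho_{n,w}$. Then
\[
\rho_{n+1}(\tau_w)=1+\ell^nX_w,\qquad\rho_{n+1}(\sigma_w)=(1+\ell^nY_w)r_w(\sigma_w),
\]
with $X_w\in kX_b$ and with $Y_w\in M$ uncontrolled. It remains to correct the $Y_w$.

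\medskip\noindent\emph{Step 2: the correction for $n=1$.}
Here $r_w(\sigma_w)\equiv1\bmod\ell^2$. Include the primes $v_X$ in $Q$, so that each $v\in Q$ carries a pair $(X_v,Y_v)$ and every element of $\cX$ occurs as some $X_v$. Let $\q_v$ be the chosen prime of $L$ above $v$.

Take any $c_{v,g}\in\F_\ell$, for $v\in Q$ and $g\in G$, and any root element $X'$. Apply Proposition \ref{kummer} with $\Omega=L(\rho_2)$, with $c_{g^{-1}\q_v}=c_{v,g}$, and with all other $c_\q$ zero. Replace $\rho_2$ by $(1+\ell\varepsilon)\rho_2$. By \eqref{effect}, this operation adds $\sum_gc_{v,g}gX'$ to $Y_v$, and it changes nothing else at the existing primes, up to conjugation. Since $\tau_{g^{-1}\q}=(g^{-1}\tau_\q g)^{\omega(g)}$, it creates $\ell+1$ new primes, each carrying the pair $(X',Y')$ with
\[
Y'=\sum_{v,g}c_{v,g}\,\omega(g)\,g^{-1}X_v .
\]

Let $P$ be the space of equivariant pairings $\beta:M\times M\to\F_\ell(1)$ with $\beta(X,C(X))=0$ for all $X\in\cX$. Define a linear form on $P$ by
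\[
\Theta(\beta)=\sum_{v\in Q}\beta(X_v,Y_v).
\]
Perform the operation with the single non-zero coefficient $c_{v_X,1}=1$, and add the new primes to $Q$. This adds $\beta(X,X')+\beta(X',X)$ to $\Theta(\beta)$. By (A2) these linear forms span the dual of $P$. So after finitely many such operations we have $\Theta=0$.

Now fix $Q$. Let $B\subseteq M^Q$ be the subgroup generated by the changes in $(Y_v)$ which come from operations with $Y'=0$. Let $(\lambda_v)$ be an $\F_\ell$-linear form on $M^Q$ vanishing on $B$ and on $\prod C(X_v)$. Because it vanishes on $B$, the formula
\[
\beta\Bigl(\sum c_{v,g}\,\omega(g)g^{-1}X_v,\ Y\Bigr)=\sum c_{v,g}\lambda_v(gY)
\]
gives a well-defined equivariant pairing. It lies in $P$ because $\lambda_v(C(X_v))=0$. Hence $\sum\lambda_v(Y_v)=\Theta(\beta)=0$. It follows that $(Y_v)\in B+\prod C(X_v)$.

Thus operations with $Y'=0$ bring every $Y_v$ into $C(X_v)$, and the primes which they create carry pairs $(X',0)$. All the pairs now have the form \eqref{liftable}, and we choose lifts $r_v$ for them. The inertia groups at the $v_X$ generate $\Gamma_1/\Gamma_2$. Since $\Gamma_2$ is the Frattini subgroup of $\Gamma_1$, the map $\tilde\rho_2$ and all later $\tilde\rho_n$ are onto.

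\medskip\noindent\emph{Step 3: the correction for $n\geq2$.}
Let $w\in Q$, and write $-Y_w$ as a sum of root elements $X_{b'}$. For each of them apply Proposition \ref{kummer}, with the single non-zero coefficient $c_{\q_w}=1$. Take $\Omega$ to be cut out, through $\tilde\rho_{n+1}$, by a large finite quotient of $\cG/\Gamma_{n+1}$, and take $\gamma=s_{b'}^\ell$. The hypothesis holds, since $\gamma$ is an $\ell$-th power in $\Gal(\Omega/L)$ and $\tau_w$ maps into $\Gamma_2$. Multiplying $\rho_{n+1}$ by $1+\ell^n\varepsilon$, with $X'=X_{b'}$, adds $X_{b'}$ to $Y_w$. At each new prime, Frobenius stays close to $s_{b'}^\ell$ and $\tau$ maps to $1+\ell^nX_{b'}$.

In the end all $Y_w$ vanish. So at every prime added at this stage, $\rho_{n+1}$ has a lift \eqref{special} with $x\in\ell^nW$ and with diagonal part close to $t^\ell$.

\medskip
Put $\rho=\varprojlim\rho_n$. The changes made to each $r_v$ converge, and only finitely many primes are added at each stage. So $\rho$ has the stated properties.
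\end{proof}

\subsection{Proof of Theorem \ref{global}}

The argument is a form of the relative deformation method of \cite[\S6]{FKP}; see also \cite[\S10]{Luo2}. By Proposition \ref{generic} we can choose the $r_v$ with $\Hom_{G_v}(r_v,r_v(1))=0$ for $v|\ell$. Let $\rho$ be given by Proposition \ref{tower}, and let $G_F$ act on $\g$ through $\rho$.

\medskip\noindent\emph{Step 1: constants.}
The groups $H^i(\Gamma_1,\g)$ and $H^i(\Gamma_1,\Hom_W(\g,W))$ are finite, by Lazard's comparison with Lie algebra cohomology \cite{Laz} and Whitehead's vanishing theorem. So the orders of $H^0(F,\g_j)$ and $H^0(F,\g_j^\dagger)$ are bounded by some $h$, independent of $j$. Also the exponents of $H^1(\cG,\g_j)$ and $H^1(\cG,\g_j^\dagger)$ are bounded.

Put $\alpha_b(Y)=(b^{-1}Yb)_{11}-(b^{-1}Yb)_{22}$. Let $Y\in\g$ and $\lambda\in\Hom_W(\g,W)$ be primitive. Since the adjoint representation is irreducible over $E$, some $b\in GL_N(W)$ has $\alpha_b(Y)\lambda(X_b)\neq0$. By compactness, $b$ can be chosen so that this product has bounded valuation.

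Choose $e\geq1$ bounding that valuation, with $\ell^e\geq h^3$, and such that $\ell^e$ kills the groups $H^1(\cG,\g_j)$ and $H^1(\cG,\g_j^\dagger)$. Put $m=10e$. By Lemma \ref{charts} there is a $c$ such that every $\rho_v$ has a chart $R_v$ of depth $c$. Enlarge $c$ so that it also serves for special representations with diagonal part close to $t^{\ell^{2m}}$. Put $n_0=2(m+c)$.

Let $\Sigma\supseteq\Sigma_0$ be a finite set outside which $\rho\bmod\ell^{n_0}$ is unramified. A class in $H^1(F,\g_m^\dagger)$ not killed by $\ell^e$ is non-zero on $\ker(\rho,\omega)$, and hence at infinitely many primes. So after enlarging $\Sigma$ we have
\begin{equation}\label{sha}
\ell^e\Sha^1_\Sigma(\g_m^\dagger)=0,
\end{equation}
and this persists when $\Sigma$ grows.

For $j\leq m$, the images of the $Z_v$ in $H^1(F_v,\g_j)$ define groups $\Sel_j$ and $\Sel_j^\dagger$. The image of $Z_v$ has order $|k|^{jd_v}|H^0(F_v,\g_j)|$. So (D3) gives
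\begin{equation}\label{count}
\frac{|\Sel_j|}{|\Sel_j^\dagger|}=|k|^{jd}\,\frac{|H^0(F,\g_j)|}{|H^0(F,\g_j^\dagger)|},\qquad d=\sum_vd_v\geq\delta\geq0 .
\end{equation}

\medskip\noindent\emph{Step 2: shrinking the dual Selmer group.}
Suppose that $\phi\in\Sel_m$ and $\psi\in\Sel_m^\dagger$ are not killed by $\ell^{7e}$. Their restrictions to $\ker(\rho,\omega)$ are homomorphisms not killed by $\ell^{6e}$. A group is not the union of two proper subgroups, so for some $\gamma'$ in this kernel neither $\phi(\gamma')$ nor $\psi(\gamma')$ is killed by $\ell^{6e}$. Hence for some $b$, both $\alpha_b(\phi(\gamma'))$ and $\langle\psi(\gamma'),X_b\rangle$ have valuation less than $m/2$.

Choose $\gamma$ mapping to $s_b$. Both cocycles vanish at $\gamma^{\ell^{2m}}$. Add to $\Sigma$ a prime $w$ with Frobenius close to $\gamma^{\ell^{2m}}\gamma'$. Let $R_w$ be the chart described by \eqref{tangent}, at an unramified special lift of $\rho_w\bmod\ell^{n_0}$ with conjugating matrix $b$. Let $\cL_w$ be the resulting local condition on $\g_m$.

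Let $\Sel'$ and $\Sel''$ be the Selmer groups for $\cL_w\cap H^1_{\mathrm{nr}}$ and $\cL_w+H^1_{\mathrm{nr}}$. The class $\phi$ shows that $|\Sel_m/\Sel'|>|k|^{m/2}$. The class $\psi$ and (D3) show that $|\Sel''/\Sel_m|<|k|^{m/2}$. The new Selmer group, modulo $\Sel'$, embeds in $\Sel''/\Sel_m$. So it is strictly smaller than $\Sel_m$. After finitely many steps, one of $\Sel_m$ and $\Sel_m^\dagger$ is killed by $\ell^{a}$, where $a=7e$. We claim that then
\begin{equation}\label{dualsel}
\ell^{8e}\Sel_m^\dagger=0 .
\end{equation}

We need only treat the case $\ell^a\Sel_m=0$. The image of $\Sel_m$ in $H^1(F,\g_{m-a})$ then dies under the map induced by $\g_{m-a}\hookrightarrow\g_m$, so it has order at most $h$. The kernel of $\Sel_m\to H^1(F,\g_{m-a})$ comes from $\Sel_a$, because the $Z_v$ are saturated. Thus $|\Sel_m|\leq h|\Sel_a|$, and \eqref{count} gives $|\Sel^\dagger_m|\leq h^2|\Sel^\dagger_a|$. The map $\Sel_a^\dagger\to\Sel_m^\dagger$ has kernel of order at most $h$ and image killed by $\ell^a$. So $|\ell^a\Sel_m^\dagger|\leq h^3\leq\ell^e$, which proves \eqref{dualsel}.

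\medskip\noindent\emph{Step 3: iteration.}
From now on $\Sigma$ is fixed. A \emph{solution of precision $n$} is a lift $\varrho$ modulo $\ell^n$ of $\rho\bmod\ell^m$, unramified outside $\Sigma$, together with vectors $y_v\equiv0\bmod\ell^{c+m}$ such that $\varrho_v\equiv R_v(y_v)$ for all $v\in\Sigma$. The reduction of $\rho$, with all $y_v=0$, is a solution of precision $n_0$. We show that a solution of precision $n\geq n_0$ yields one of precision $n+e$, congruent to it modulo $\ell^{n-9e}$.

The obstruction to lifting $\varrho$ modulo $\ell^{n+m}$ is a class $o\in\Sha^2_\Sigma(\g_m)$. The obstruction to lifting $\varrho\bmod\ell^{n-e}$ modulo $\ell^{n-e+m}$ is $\ell^eo$, as one sees by using the same set-theoretic lift. It vanishes by (D1) and \eqref{sha}. Let $\varrho'$ be such a lift, and write
\[
\varrho'_v=(1+\ell^{n-e}z_v)R_v(y_v),\qquad z_v\in Z^1(G_v,\g_m).
\]
By (D2) and \eqref{dualsel} there is a cocycle $f:G_{F,\Sigma}\to\g_m$ such that each $\ell^{8e}z_v-f_v$ is the reduction of some $u_v\in Z_v$. Put $n'=n-9e$, so that $n'+m=n+e$, and put $\varrho''=(1-\ell^{n'}f)\varrho'$ modulo $\ell^{n+e}$. Choose $y_v'$ with $dR_v(y_v')=\ell^cu_v$. Since $n'-c\geq c+m$, Taylor's formula gives
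\[
\varrho_v''\equiv(1+\ell^{n'}u_v)R_v(y_v)\equiv R_v(y_v+\ell^{n'-c}y_v')\pmod{\ell^{n+e}} .
\]
This is the required solution. The iteration converges to a lift $\rho^*:G_{F,\Sigma}\to GL_N(W)$, with $\rho^*_v=R_v(y_v^*)$ for $v\in\Sigma$.

\medskip\noindent\emph{Step 4: the family.}
The derivative of $R_v$ at $y_v^*$ is congruent to $dR_v$ modulo $\ell^{c+1}$, so it has rank at least $N^2-1+d_v$. Its image contains the coboundaries for $\rho_v^*$. By (D3), in the limit over the modules $\g_j$ attached to $\rho^*$, the corresponding Selmer group over $E$ has dimension at least $\delta$. Clearing denominators, we find cocycles $\phi_1,\dots,\phi_\delta:G_{F,\Sigma}\to\ad^0\rho^*$ with independent classes, whose restrictions lie in the images of these derivatives.

For large $n$, the representation $(1+\ell^n\sum T_i\phi_i)\rho^*$ is then a solution of precision $2n$ with coefficients in $W[T_1,\dots,T_\delta]$. Step 3 applies over this ring, one monomial at a time, and all corrections can be taken without constant term. The limit is a representation over $W[[T_1,\dots,T_\delta]]$ with value $\rho^*$ at $0$. Its partial derivatives there are congruent to the $\ell^n\phi_i$ modulo $\ell^{2n-9e}$, so their classes are independent if $n$ is large. \qed

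\subsection{Examples of ample representations}

\begin{proposition}\label{ample}
The representation $\rb$ is ample in each of the following cases.
\begin{enumerate}
\item[(i)] $N\geq3$ and the image of $\rb$ contains $SL_N(k)$.
\item[(ii)] $\ell\geq5$, $\ell$ divides $|\Hb|$, and $\Hb$ has an absolutely irreducible normal subgroup $\Delta$ such that $H^1(\Delta,k)=H^2(\Delta,k)=0$ and every $\ell$-element $g\in\Delta$ is conjugate in $\Delta$ to $g^a$ for some $a\not\equiv1\bmod\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i) we have $\Hb=SL_N(k)$, and in case (ii) we have $H^0(\Delta,M^\vee)=0$. So (A1) holds. By Lemma \ref{sln} in case (i), and by Lemma \ref{pairings} and (A1) in case (ii), every admissible $\Hb$-invariant pairing is a trace pairing. Trace pairings are symmetric, which gives (A2) for odd $\ell$. For $\ell=2$, evaluating at $X=E_{11}+E_{22}$ and $Y=y(E_{11}+E_{33})$ gives $\Tr(cy)=0$ for all $y\in k$, so again (A2) holds.

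By (A1), $H^1(\cG,M^\dagger)$ embeds in $H^1(\cH,M^\vee)$. Let $\psi$ be an undetected class in the latter group. We must show that $\psi=0$.

The pairing $\Tr\langle\psi(1+\ell Y),X\rangle$ is invariant. It is admissible, because for a root element $X$ and $Y\in C(X)$ the pair $(1+\ell Y,X)$ lifts to a commuting pair in $\Gamma_1\times\g$ with nilpotent second member. So $\langle\psi(1+\ell Y),X\rangle=c\tr XY$ for some $c$.

We show that $c=0$. Choose $g\in\Hb$ of order $d=\ell$ if $\ell$ is odd. If $\ell=2$, choose $g$ of order $d=4$ with a single non-trivial Jordan block, of size $3$. Put $g$ in Jordan form with a largest block first, and lift it to the Jordan matrix $u\in\cH$. Let $Z=E_{21}$ if $\ell$ is odd, and $Z=E_{31}$ if $\ell=2$. Then $u^d=1+\ell Y$ with $\tr YZ\equiv1$. The matrix
\[
X=\sum_{i<d}g^{-i}Zg^i=(\operatorname{Ad}g-1)^{d-1}Z
\]
is strictly upper triangular, is supported in the first block, and commutes with $g$. So it lifts to a nilpotent matrix commuting with $u$. Therefore $c=\langle\psi(u^d),Z\rangle=\langle\psi(u),X\rangle=0$.

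Thus $\psi$ comes from $H^1(\Hb,M^\vee)$. In case (i) this group vanishes by Lemma \ref{sln}, and we are done.

In case (ii), lift $\psi|_\Delta$ to a cocycle $\tilde\psi$ with values in $\mathfrak{gl}_N(k)$. Let $g\neq1$ be an $\ell$-element of $\Delta$, with Jordan lift $u$. Consider the linear form $f_g(X)=\tr(\tilde\psi(g)X)$ on the commuting algebra of $g$. That algebra is the reduction of the commuting algebra of $u$, which is the sum of a nilpotent ideal and one matrix algebra for each block size. As $\psi$ is undetected, $f_g$ is a combination of the traces on these matrix algebras. In particular it is invariant under the normaliser of $\langle g\rangle$. Conjugating $g$ to $g^a$ now gives $f_g=f_{g^a}=af_g$. So $f_g=0$, which says that $\tilde\psi$ is a coboundary on $\langle g\rangle$.

Hence $\tilde\psi$ is a coboundary on every cyclic subgroup of $\Delta$. The deformation of $\Delta\subset GL_N(k)$ to the dual numbers which it defines therefore has traces in $k$. By Carayol's theorem \cite{Car} this deformation is trivial. So $\psi|_\Delta=0$, and $\psi=0$ because $H^0(\Delta,M^\vee)=0$.
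\end{proof}

\section{Lifting Galois representations to the Witt vectors}

\subsection{Proof of the main theorem}

Part (a) follows from Theorem \ref{global} and Proposition \ref{ample}(i).

We prove (b). By \cite[Theorem 1.1]{Luo1}, every $\rb_v$ lifts to $W$. If $\ell\nmid N$, such a lift can be twisted to have determinant $\chi$. In the other two cases every $\rb_v$ has a lift whose determinant has finite order, by Theorem \ref{finitedet} (this is clear for $v|\infty$). For odd $\ell$ that determinant is the Teichm\"uller lift.

For $\ell=2$ it is the Teichm\"uller lift times some $\epsilon_v:G_v\to\{\pm1\}$. We need a global quadratic character $\epsilon$ equal to $\epsilon_v$ at the places dividing $2\infty$ and the ramified places of $\rb$, and otherwise ramified only at primes where $\rb_v$ is trivial. The image of $\rb$ has no quotient of order $2$. So every non-zero class in $H^1(F,\mu_2)$ is non-zero at infinitely many such primes, and (D2) provides $\epsilon$. At the new ramified primes use the lift $\epsilon\oplus1\oplus\dots\oplus1$. This proves (b).

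We turn to (c). Suppose first that $\delta=0$. Take $\rho$ from (a) and (b), unramified outside $\Sigma$. The universal ring $R$ for deformations with determinant $\chi$ unramified outside $\Sigma$ is Noetherian, and it is topologically generated by traces of Frobenius elements \cite{Car}. So the kernel of the map $R\to W$ defined by $\rho$ is generated by finitely many elements $\tr\rho^{\mathrm{univ}}(\sigma_v)-\tr\rho(\sigma_v)$. Prescribing these traces gives a global deformation condition with universal ring $W$.

Now let $\delta\geq2N-2$. We argue as in \cite[\S5]{Man}, with different auxiliary primes. Impose only the determinant at $v|\ell$, which is a smooth condition by hypothesis. Impose the conditions of Lemma \ref{minimal} elsewhere. By (D3), $\dim\Sel-\dim\Sel^\dagger=\delta$.

Suppose that $0\neq\psi\in\Sel^\dagger$. As $\ell\nmid N$, the proof of Lemma \ref{sln} shows that $M$ and $M^\dagger$ are simple $\F_\ell[G_F]$-modules with endomorphism field $k$. Choose independent $\phi_1,\dots,\phi_{N-1}\in\Sel$, and if $M\cong M^\dagger$ choose them so that their span does not contain $\psi$. By Lemma \ref{sln}, restriction of classes to $L=F(\rb,\mu_\ell)$ is injective. Hence
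\[
(\psi,\phi_1,\dots,\phi_{N-1}):G_L\longrightarrow M^\dagger\oplus M^{N-1}
\]
is onto. By the Chebotarev theorem there is a new prime $w$, as in Lemma \ref{steinberg}, at which $\psi$ is non-zero and the $\phi_i$ form a basis of $H^1_{\mathrm{nr}}(F_w,M)$.

Impose the condition of that lemma at $w$. By reciprocity against the $\phi_i$, a class in the new dual Selmer group is orthogonal at $w$ to $H^1_{\mathrm{nr}}(F_w,M)$. It is also orthogonal to a complement, so it vanishes at $w$. Thus the new dual Selmer group lies in the old one and omits $\psi$, while the difference of dimensions is still $\delta$. Repeating, we reach $\Sel^\dagger=0$, and the universal ring is then $W[[T_1,\dots,T_\delta]]$. \qed

\medskip
B\"ockle \cite{Boc} observed that local determinants cannot always be prescribed when $\ell|N$. This does happen for representations with large image.

\begin{example}\label{sharp}
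Let $\ell|N$, and let $g\in SL_N(k)$ be a sum of unipotent Jordan blocks of size $\ell$. Put $F_0=\Q(\mu_{\ell^2})$, and let $v_0$ be a prime of $F_0$ inert in $F_0(\mu_{\ell^3})$. Embed $SL_N(k)$ in a symmetric group $S_n$. By weak approximation and Krasner's lemma, there is an $S_n$-extension of $F_0$ whose decomposition and inertia groups at some prime above $v_0$ both equal $\langle g\rangle$. Let $F$ be the fixed field of $SL_N(k)$, let $\rb$ be the tautological representation, and let $v$ be the resulting prime of $F$. Let $\chi$ be the restriction to $G_F$ of a character of $\Gal(F_0(\mu_{\ell^\infty})/F_0)\cong\Z_\ell$ sending a generator to $1+\ell$. Then $\chi(\sigma_v)\not\equiv1\bmod\ell^2$.

Choose $\sigma_v\in\ker\rb$. In any lift modulo $\ell^2$ it maps to some $1+\ell Y$, and this commutes with the image of $\tau_v$ because $q_v\equiv1\bmod\ell^2$. So $Y$ is an endomorphism of a free $k[\langle g\rangle]$-module, and $\tr Y=0$. Hence $\rb$ has no lift with determinant $\chi$, even modulo $\ell^2$.
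\end{example}

\subsection{A lifting result for semisimple representations}

Let $\ell\geq5$. Call a finite simple group \emph{$\ell$-bad} if it is one of the following:
\begin{itemize}
\item a group of type $A_n^\epsilon$ $(n\geq2)$, $D_{2n+1}^\epsilon$ or $E_6^\epsilon$ over $\F_q$ with $q\equiv\epsilon\bmod\ell$, where $\epsilon=1$ for the split form and $\epsilon=-1$ for the twisted form;
\item a group $E_8(5^f)$, if $\ell=5$.
\end{itemize}

\begin{theorem}\label{semisimple}
Let $F$ be a number field and let $\rb:G_F\to GL_N(k)$ be semisimple, with $N\geq1$. Assume one of the following:
\begin{enumerate}
\item[(i)] $\ell\geq5$ and $N<(\ell-1)(\ell-2)$;
\item[(ii)] $\ell\geq5$ and no subquotient of the image of $\rb$ is $\ell$-bad;
\item[(iii)] the field cut out by $\ad\rb$ does not contain $\mu_\ell$.
\end{enumerate}
Then $\rb$ has a finitely ramified lift to $GL_N(W(k'))$ for some finite extension $k'/k$.
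\end{theorem}

\begin{lemma}\label{simple}
Let $\ell\geq5$, and let $S$ be a non-abelian finite simple group. If $S$ is not $\ell$-bad, then its Schur multiplier has order prime to $\ell$, and there is an $a\not\equiv1\bmod\ell$ such that every $\ell$-element of $S$ is conjugate to its $a$-th power. If $S$ is $\ell$-bad, then its non-trivial projective representations in characteristic $\ell$ have dimension at least $(\ell-1)(\ell-2)$.
\end{lemma}

\begin{proof}
We use the classification. A prime $\ell\geq5$ divides the multiplier only in type $A_n^\epsilon$ with $\ell\mid\gcd(n+1,q-\epsilon)$; see \cite{Atlas}. Such groups are $\ell$-bad.

For alternating groups take $a=4$, by squaring a permutation which conjugates $g$ to $g^2$. For groups of Lie type in characteristic $\ell$, other than $E_8(5^f)$, the prime $\ell$ is good. Every unipotent element $g$ is then conjugate to $g^{j^2}$ for all $j$ prime to $\ell$ \cite{TZ}, so again $a=4$ serves. For the sporadic groups and the Tits group, Burnside's transfer theorem provides $a$ when the Sylow $\ell$-subgroups are cyclic. In the remaining cases the character values on $\ell$-elements lie in the quadratic subfield of $\Q(\mu_\ell)$ \cite{Atlas}, and $a=4$ serves.

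Let $S$ be of Lie type in another characteristic. Its $\ell$-elements lift to semisimple elements of the simply connected group. These have connected centralisers, so geometric conjugacy implies rational conjugacy. If $-1$ lies in the Weyl group, take $a=-1$. Otherwise the type is $A_n^\epsilon$ $(n\geq2)$, $D_{2n+1}^\epsilon$ or $E_6^\epsilon$. Frobenius then acts on a maximal torus as the $\epsilon q$-th power, up to the Weyl group, so we can take $a=\epsilon q$.

For an $\ell$-bad group of the first kind we have $q\geq\ell-1$, and the bounds of \cite{LS} give dimension at least $q(q-1)$. For $E_8(5^f)$ the dimension is at least $248$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semisimple}]
We enlarge $k$ as needed and use induction on $N$, for all $F$ at once. Characters have Teichm\"uller lifts, so we may assume that $\rb$ is absolutely irreducible and $N\geq2$.

Suppose that some normal subgroup of the image is neither scalar nor absolutely irreducible. By Clifford theory, $\rb$ is then either induced from a smaller representation, or a tensor product of two smaller projective representations. In the second case the factors lift to linear representations, by Tate's theorem that $H^2(G_F,\Q/\Z)=0$ \cite{Ser}. Each of the three hypotheses passes to the smaller representations, and we induce or tensor their lifts. So we may assume that there is no such normal subgroup.

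If $\ell\nmid|\Hb|$, then the image is $\ell$-solvable. The canonical lift of \cite{Isa}, recalled in the proof of Theorem \ref{finitedet}, is then as required. So assume that $\ell$ divides $|\Hb|$. Choose a minimal normal subgroup of the projective image of $\rb$ inside the image of $\Hb$, and let $\Delta$ be its preimage in $\Hb$. Then $\Delta$ is absolutely irreducible. So its projective image is not an $\ell$-group: it has order prime to $\ell$, or it is a power of a non-abelian simple group $S$. In particular $H^1(\Delta,k)=0$, and (A1) holds.

Let $\chi$ be the Teichm\"uller lift of $\det\rb$. Under (iii), the group $\cG$ has a central element which acts trivially on $M$ and non-trivially on $\F_\ell(1)$. Then $H^1(\cG,M^\dagger)=0$ and there are no non-zero equivariant pairings, so $\rb$ is ample. Under (i) or (ii), the group $S$, if it occurs, is not $\ell$-bad. So $\rb$ is ample by Lemma \ref{simple} and Proposition \ref{ample}(ii).

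In all three cases $\ell$ is odd, so Theorem \ref{finitedet} provides local lifts with determinant $\chi$. Theorem \ref{global} completes the proof.
\end{proof}

\end{document}
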